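\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{proof}{\par\noindent\textbf{Proof}\hspace{1em}}{\hfill$\Box$\par\medskip}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\Pa}{\mathsf{P}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title{\bf On projective planes and generalized quadrangles definable in algebraically closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize \texttt{Keywords:} projective plane, generalized quadrangle, constructible set, Payne derivation.\\ \texttt{MSC Code:} 51E12, 51A35, 03C60}

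\begin{abstract}
We show that every infinite projective plane interpretable in an algebraically closed field, of any characteristic, is the Pappian plane over that field. In characteristic different from 2 we also determine the infinite generalized quadrangles interpretable in such a field. Up to duality there are exactly two, the symplectic quadrangle and its Payne derivative. We assume neither that the geometric operations are continuous nor that any automorphisms exist.
\end{abstract}

\section{Introduction}
\subsection{Background of the problem}

Which projective planes can be described by polynomial equations over an algebraically closed field? When the points and lines form varieties and the geometric operations respect that structure, the question goes back to Strambach \cite{Str}. Kramer \& Tent \cite{KT} treated all generalized polygons in this setting. They proved that in characteristic 0 the only \emph{algebraic polygons}, up to duality, are the Pappian plane, the symplectic quadrangle and the split Cayley hexagon. Theirs is the earlier work closest to ours.

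Here we only ask that points, lines and incidence be \emph{constructible}, that is, given by equations and inequations. Two subjects lead to this hypothesis.

\begin{itemize}
\item \textbf{Model theory.} The constructible geometries are those interpretable in the field. They have finite Morley rank, but this says little: Baldwin \cite{Bal} built non-Desarguesian planes of Morley rank 2, and Tent \cite{Ten} built non-Moufang polygons of finite Morley rank with large automorphism groups. The classification by Kramer, Tent \& Van Maldeghem \cite{KTV} assumes the Moufang condition. To our knowledge it has remained open whether an algebraically closed field can interpret an infinite non-Desarguesian plane.

\item \textbf{Finite geometry.} Some families of finite planes and quadrangles are given by one system of equations and inequations which works over all extensions of a finite field. Such a family is a constructible geometry over the algebraic closure, and one would like to list all of them.
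\end{itemize}

We solve the problem for planes in every characteristic, and for quadrangles in characteristic different from 2. The answer for quadrangles differs from that of Kramer \& Tent. A constructible geometry can be cut along a hypersurface and completed in another way, and the derivation of Payne \cite{Pay} does precisely this. We prove that it is the only such modification. We do not classify the quadrangles in characteristic 2, where further examples exist, and we do not treat hexagons.

\subsection{The three steps of the proof}

First we determine the residues of rank one, i.e., the point rows and the line pencils. Near a general flag, the short closed walks in the incidence graph form a local complete intersection. Since there are no short cycles, its components can be listed, and Hartshorne's connectedness theorem \cite{Har} forces the residues to be curves.

Next we recognize the generic part of the geometry from one residue. Projection turns every generic point into a function on that curve, and these functions fill an affine space of polynomials of degree at most 2.

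Finally we find all geometries with this generic part. One misplaced incidence produces a family of misplaced incidences of maximal dimension, and such a family would behave like a correlation which the classical geometry does not possess.

\section{Definable planes and quadrangles}
\subsection{The axioms}

A \emph{generalized $m$-gon} $\Gamma$ is a point-line geometry whose incidence graph has diameter $m$ and girth $2m$, with all valencies at least 3. \emph{Throughout, $m\in\{3,4\}$}, so $\Gamma$ is a projective plane or a generalized quadrangle. Points and lines are called \emph{elements}. The set $\Gamma(v)$ of elements incident with $v$ is the \emph{panel} of $v$. Elements at distance $m$ are \emph{opposite}. If $u\neq v$ are not opposite, then $\proj_vu$ is the unique member of $\Gamma(v)$ nearest to $u$. For opposite $u,v$, projection is a bijection $\Gamma(u)\to\Gamma(v)$, called a \emph{perspectivity}. Panels of elements of the same type are related by products of perspectivities. For a point $v$ of a quadrangle, $v^\perp$ is the set of points collinear with $v$. See \cite{VM} for these notions.

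Let $\K$ be an algebraically closed field. We call $\Gamma$ \emph{definable} if its point set, line set and incidence relation are constructible subsets of affine spaces over $\K$. A map is definable if its graph is constructible. By elimination of quantifiers and of imaginaries \cite[Section 3.2]{Mar}, every geometry interpretable in $\K$ is definably isomorphic to a definable one.

\subsection{Examples}

\textbf{The Pappian plane.} This is the geometry of points and lines of $\PP^2(\K)$.

\textbf{The symplectic quadrangle.} Fix a nondegenerate alternating form $\langle\cdot,\cdot\rangle$ on $\K^4$, with polarity $\perp$. A line of $\PP^3(\K)$ is \emph{isotropic} if the form vanishes on it, and \emph{hyperbolic} otherwise. The quadrangle $\W(\K)$ consists of all points and all isotropic lines. By the Klein correspondence, its dual is the quadrangle $\Q(4,\K)$ of points and lines on a smooth quadric in $\PP^4(\K)$.

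\textbf{The Payne derivative.} Fix a point $\infty$ of $\PP^3(\K)$. The points of $\Pa(\K)$ are the points outside the plane $\infty^\perp$. Its lines are the lines not contained in that plane which are isotropic or pass through $\infty$. Over finite fields these quadrangles are due to Ahrens \& Szekeres \cite{AS} and Payne \cite{Pay}; for arbitrary fields see \cite{GJS}.

\section{Main result}

\textbf{Main Result.} \emph{Let $\K$ be an algebraically closed field.}
\begin{itemize}
\item[$m=3$] \emph{Every infinite projective plane definable in $\K$ is definably isomorphic to $\PP^2(\K)$.}
\item[$m=4$] \emph{If $\operatorname{char}\K\neq2$, then every infinite generalized quadrangle definable in $\K$ is definably isomorphic to exactly one of $\W(\K)$, $\Pa(\K)$ and their duals.}
\end{itemize}

For finite geometries this has the following consequence.

\medskip
\textbf{Main Corollary.} \emph{Let $\Gamma$ be an infinite point-line geometry over $\overline{\F}_q$, given by constructible sets defined over $\F_q$, and let $\Gamma_r$ be the geometry of its $\F_{q^r}$-rational elements.}
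\begin{itemize}
\item \emph{If all $\Gamma_r$ are projective planes, then all of them are Desarguesian.}
\item \emph{If $q$ is odd and all $\Gamma_r$ are generalized quadrangles, then, for all $r$ divisible by a suitable integer, $\Gamma_r$ or its dual is isomorphic to $\W(\F_{q^r})$ or $\Pa(\F_{q^r})$.}
\end{itemize}

\begin{rem}\rm
The statements on quadrangles fail in characteristic 2. Let $O$ be the oval obtained from a conic by exchanging one point for the nucleus. The Tits quadrangles $T_2(O)$ over the fields $\F_{2^r}$ form a family as in the corollary. They have order $(2^r,2^r)$ and are not classical for $r\geq3$; see \cite[3.2.2]{PT}.
\end{rem}

Section~\ref{prelim} contains the results common to planes and quadrangles. In Section~\ref{generic} we identify the generic part of the geometry, in all characteristics. In Section~\ref{completion} we exclude all completions other than the listed ones. In the last section we verify the examples and deduce the corollary.

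\section{Preliminary results on definable polygons}\label{prelim}

Let $\Gamma$ be an infinite definable generalized $m$-gon. An extension of algebraically closed fields is elementary, so the existence of a definable isomorphism descends along it. Hence we may assume that $\K$ is uncountable. Let $p$ be its characteristic exponent.

We use generic elements in the manner of Weil. All data are defined over a countable algebraically closed subfield $k$, which we enlarge when convenient. Parameter sets $A$ are countable and tacitly contain $k$. We write $\acl(A)$ for the algebraic closure of $k(A)$. The \emph{dimension} of a tuple over $A$ is its transcendence degree. An element of an $A$-definable set $X$ is \emph{generic} over $A$ if its dimension over $A$ is $\dim X$. \emph{Unless stated otherwise, a generic element is chosen generic over everything chosen before it.} The set $X$ has \emph{degree $1$} if it has only one component of top dimension. In that case its generic elements over $A$ are conjugate under $\operatorname{Aut}(\K/A)$.

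All panels of lines have the same dimension $s$, and all panels of points have the same dimension $t$. If $m=3$, then $s=t$.

\begin{lemma}\label{infinite}
All panels are infinite.
\end{lemma}

\begin{proof}
Otherwise $m=4$ and, up to duality, lines have a finite number $\sigma+1$ of points while pencils are infinite. Consider the assertion that, for some values of the parameters, the formulas defining $\Gamma$ define a generalized quadrangle with $\sigma+1$ points on each line and at least $\sigma^2+2$ lines on some point. This is a first order sentence, so it holds in the algebraic closure of some finite field. Take a finite subfield over which the parameters, an ordinary pentagon, all points of one line and $\sigma^2+2$ concurrent lines are rational. The rational elements are the fixed elements of an automorphism, so they form a finite generalized quadrangle, of order $(\sigma,\tau)$ with $\tau>\sigma^2$. This contradicts Higman's inequality $\tau\leq\sigma^2$; see \cite[1.2.3]{PT}.
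\end{proof}

The next lemma uses Hartshorne's theorem \cite{Har}, \cite[Theorem 18.12]{Eis}: \emph{if the spectrum of a Cohen--Macaulay local ring is the union of two closed sets, neither containing the other, then their intersection has codimension at most $1$.}

\begin{lemma}[The Closed Walk Lemma]\label{dimone}
We have $s=t=1$.
\end{lemma}

\begin{proof}
By duality assume $1\leq s\leq t$. Counting the choices in a minimal gallery from a fixed flag, we see that the set of flags has dimension $D=m(s+t)/2$. The sets of points and lines have dimensions $D-t$ and $D-s$. Choose a smooth irreducible locally closed set $F$ of flags, of dimension $D$. After shrinking $F$, its two projections are flat morphisms to smooth varieties of points and of lines. These varieties have dimensions $D-t$ and $D-s$, and the fibres have pure dimensions $t$ and $s$.

Put $r=m-1$, and let $V\subseteq F^{2r}$ be the scheme of tuples
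$$\big((y_1,\ell_1),(y_2,\ell_1),(y_2,\ell_2),\ldots,(y_r,\ell_r),(y_1,\ell_r)\big).$$
It is locally defined by $r(2D-s-t)$ equations in a smooth variety of dimension $2rD$. So each of its components has dimension at least $r(s+t)$.

Let $V_0\subseteq V$ be the closed set where all $\ell_i$ coincide, and $V_1$ the closed set where two of the $y_i$ coincide. As the girth exceeds $2r$, we have $V=V_0\cup V_1$. By flatness, $V_0$ has pure dimension $D+(r-1)s$, and $V_0\cap V_1$ has codimension $s$ in $V_0$. Hence the components of $V_0$ are components of $V$. For $m=4$ this gives $4s+2t\geq3s+3t$. So $s=t$ in both cases.

A closed walk of length $2r$ runs through a tree with at most $r$ edges. Therefore $\dim V\leq D+(r-1)s=r(s+t)$. Thus $V$ is a local complete intersection, and in particular Cohen--Macaulay. A constant tuple lies in $V_0$. It also lies in the set where all $y_i$ coincide, and no component of that set is contained in $V_0$. By Hartshorne's theorem, $V_0$ meets the union of the other components of $V$ in codimension at most 1. That union lies in $V_1$, so $s=1$.
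\end{proof}

\begin{lemma}\label{degone}
All panels have degree $1$.
\end{lemma}

\begin{proof}
By duality we only consider lines. Suppose their panels have several components of dimension 1. Call two generic points of a line \emph{alike} if they belong to the same component. A definable bijection between two lines preserves this relation, and its negation, for points which are generic over its parameters.

Let $m=3$ and add two lines $\ell,\ell'$ to $k$. Choose generic $a,b$ on $\ell$ which are alike, and generic $a',b'$ on $\ell'$ which are not. Let $c=aa'\cap bb'$. The tuple $(c,a,b)$ determines $(a,b,a',b')$, so $a,b$ are generic over $c$. The projection from $c$ now gives a contradiction.

Let $m=4$. Choose a generic point $b$, two generic lines through it, a generic point $a$ on the first which is alike to $b$, and a generic point $w$ on the second which is not. Then $(a,b,w)$ has dimension 7. So $(a,w)$ has dimension 6 and $b$ is generic in $a^\perp\cap w^\perp$. If $z,z'$ are any two independent generic points of $a^\perp\cap w^\perp$, then the quadrangle $(a,z,w,z')$ has dimension 8. It is determined by the lines $az,z'w$ and the points $a,z$, so these points are generic on $az$ over the two lines. Hence $a,z$ are alike if and only if $z',w$ are. Taking $z,z'$ generic over $b$ as well, we find successively that $(z,w)$, $(a,z')$ and $(b,w)$ are alike, a contradiction.
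\end{proof}

From now on, walks in the incidence graph are non-stammering. The walks of length $j$ from a given element form a set of dimension $j$ and degree 1. Those of length $m-1$ are determined by their ends. So the point set and the line set have dimension $m-1$ and degree 1, and the set of all walks of given type and length has degree 1. We use the following facts freely.

\begin{itemize}
\item[(G1)] Subwalks and the reverse of a generic walk are generic. A generic walk of length at least $m-1$ from a given element $v$ ends in an element which is generic over $v$. For length $m-1$ the converse holds too.

\item[(G2)] If $(v_0,v_1)$ is a generic flag over $A$, then $\acl(A,v_0)\cap\acl(A,v_1)=\acl(A)$. Indeed, extend the flag to a generic walk. As $v_{i+1}$ and $v_{i-1}$ are conjugate over $\acl(A,v_i)$, the intersection lies in every $\acl(A,v_i)$, and $v_{m-1}$ is independent of $v_0$.

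\item[(G3)] Let $(a,b)$ be a generic point of an irreducible variety $V$ over $A$, with $a$ definable over $(A,b)$. Then $(a',b)\in V$ implies $a'=a$. Indeed, $(a',b)$ is generic as well, hence conjugate to $(a,b)$.

\item[(G4)] Consider definable sets of dimension $d$ and degree 1 whose pairwise intersections have smaller dimension. A definable set of dimension at most $d$ contains the generic elements of only finitely many of them.
\end{itemize}

Up to finitely many elements, a panel is a smooth projective curve. Outside a finite set, a definable bijection of panels agrees with a bijection of these curves, its \emph{germ}. The germ is composed of an isomorphism and the $e$-th power of the Frobenius map, for an integer $e$, its \emph{exponent} (with $e=0$ in characteristic 0). A \emph{coordinate} on a panel is a definable map to $\K$ which is injective outside a finite set.

\begin{lemma}\label{coord}
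There are coordinates $\xi_v$ on the panels of the generic elements $v$, depending definably on $v$, with the following property. If $\ell$ is a generic line and $n$ is a generic element opposite $\ell$, then the germ of the perspectivity $\Gamma(\ell)\to\Gamma(n)$ is a M\"obius transformation in the coordinates $\xi_\ell,\xi_n$.
\end{lemma}

\begin{proof}
Let $x$ be a generic line if $m=3$, and a generic point if $m=4$. Choose generic $n_1,n_2\in\Gamma(x)$ and a generic line $\ell$. The element $x$ is generic in $\Gamma(n_i)$ over $(n_i,\ell)$. Hence the germ $g$ of the product $\Gamma(n_1)\to\Gamma(\ell)\to\Gamma(n_2)$ sends $x$ to $x$.

Suppose these curves have positive genus. Then only finitely many germs of a given exponent send $x$ to $x$, so $g$ is defined over $\acl(x,n_1,n_2)$. For generic $y$ on $\ell$, the pair $(\proj_{n_1}y,\proj_{n_2}y)$ then has dimension 1 over that field. But $y$ has dimension $m-1$ over that field, and at most $m-3$ over the pair. This contradiction, and its dual, show that all panels are rational curves.

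Fix a point and a line over $k$, with a coordinate on each of their panels. A generic element $v$ is opposite one of them, and we obtain $\xi_v$ by composing with the perspectivity. In these coordinates the germ in the statement is $u\mapsto g(u^{p^e})$, with $g$ a M\"obius transformation and $e$ the same for all generic pairs $(\ell,n)$. If $m=4$, then $(n,\ell)$ is also such a pair, so $e=-e=0$. If $m=3$, then we achieve $e=0$ by composing the coordinates on the pencils with a power of the Frobenius map.
\end{proof}

Let $x$ be as in the previous proof and put $k_x=\acl(x)$. We now use the letter $t$ for a coordinate on $\Gamma(x)$ defined over $k_x$. Definable functions on $\Gamma(x)$, taken up to finitely many values, are identified with the elements of the perfect closure of $\K(t)$. For generic $n\in\Gamma(x)$, and for a point $y$ generic over $k_x$, we put
$$\eta_n=\frac1{\xi_n-\xi_n(x)},\qquad \tau_y(n)=\eta_n(\proj_ny).$$
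For a generic line $\ell$ we put $t_\ell=t(\proj_x\ell)$ and $\zeta_\ell=1/(\xi_\ell-\xi_\ell(\proj_\ell x))$.

\begin{lemma}\label{linear}
For a suitable choice of $t$, there are a nonzero function $h$ defined over $k_x$ and an integer $a$ prime to $p$, with $1\leq a\leq m-2$, such that the following holds. Let $U$ be the space of polynomials in $t$ of degree at most $a$.
\begin{itemize}
\item[$(1)$] If $\ell$ is a generic line and $y$ is generic on $\ell$, then
$$\tau_y=c_\ell\,\zeta_\ell(y)\,h\cdot(t-t_\ell)^a+\beta_\ell,$$
where the scalar $c_\ell\neq0$ and the function $\beta_\ell$ do not depend on $y$.
\item[$(2)$] If each of $y,y'$ is generic over $k_x$, then $\tau_y-\tau_{y'}\in hU$. If $y$ is also generic over $y'$, then $(\tau_y-\tau_{y'})/h$ is generic in $U$ over $(x,y')$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\ell$ and $y$ as in (1), and then a generic $n\in\Gamma(x)$. The pair $(\ell,n)$ is generic over $k$, and both $y$ and $x$ are generic in their panels over $(\ell,n)$. So the M\"obius transformation of Lemma~\ref{coord} sends $y$ to $\proj_ny$ and $\proj_\ell x$ to $x$. It is therefore affine in the coordinates $\zeta_\ell,\eta_n$. Thus $\tau_y=\zeta_\ell(y)\alpha_\ell+\beta_\ell$, for functions $\alpha_\ell\neq0$ and $\beta_\ell$ defined over $(x,\ell)$.

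Let $y,y'$ be two generic points of $\ell$, so that $\alpha_\ell$ is a scalar multiple of $\tau_y-\tau_{y'}$. Let $t_0\in\K\setminus k_x$ be a zero or a pole of $\alpha_\ell$. It is algebraic over $(x,\ell)$. By (G2) it is the coordinate of an element $n_0\in\Gamma(x)$ which is generic over $y$, and also over $y'$. So $\tau_y$ and $\tau_{y'}$ are finite at $t_0$, where they are given by their defining formula. Hence $t_0$ is a zero and $\proj_{n_0}y=\proj_{n_0}y'$. Then $n_0$ is not opposite $\ell$, that is, $n_0=\proj_x\ell$. Conversely, $\proj_x\ell$ is generic in $\Gamma(x)$ over each of $y,y'$, and these points have the same projection onto it. So $t_\ell$ is a zero.

Consequently $\alpha_\ell=c_\ell h\cdot(t-t_\ell)^a$, with $h$ defined over $k_x$ and $0<a\in\mathbb{Z}[1/p]$. By conjugacy, $h$ and $a$ do not depend on $\ell$. Replacing $t$ with a Frobenius power, we may assume that $a$ is an integer prime to $p$.

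Let $U'$ be the span of all $(t-c)^a$, $c\in\K$. Two independent generic points are the ends of a generic walk, so their functions differ by an element of $hU'$. Comparing with a third point, we see that this holds for any two generic points. Fix $y'$, and let $Y\subseteq U'$ be the locus of $(\tau_y-\tau_{y'})/h$ over $\acl(x,y')$, for generic $y$. Moving $y$ along a generic line through it, we see that $Y$ is stable under addition of $\lambda(t-c)^a$ for generic, hence for all, $\lambda$ and $c$. So $Y=U'$, and $\dim U'\leq m-1$. As $a\neq0$ in $\K$, the space $U'$ contains $1,t,t^{a-1},t^a$. Hence $a\leq m-2$ and $U'=U$.
\end{proof}

Since all generic choices of $x$ are conjugate, $a$ does not depend on $x$.

\section{Recognizing the generic part of the geometry}\label{generic}

A \emph{generic embedding} of $\Gamma$ is a definable injection $\varphi$ into $\PP^{m-1}(\K)$, defined on a set containing the generic points, which maps the generic points of a generic line $\ell$ into a projective line $\psi(\ell)$. If $m=4$, then we require $\psi(\ell)$ to be isotropic. By compactness, it suffices to check injectivity on generic points.

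An infinite definable subset of a projective line is cofinite. So if a definable injection maps the generic elements of a panel into a projective line, then it maps them \emph{onto} the generic points of that line, over any set of parameters. In particular, $\psi$ is injective on generic lines.

\begin{prop}\label{genplane}
If $m=3$, then $\Gamma$ has a generic embedding.
\end{prop}

\begin{proof}
Add $x$ and a generic point $y_0$ to the parameters, and put $\varphi(y)=(\tau_y-\tau_{y_0})/h\in U\cong\K^2$. By Lemma~\ref{linear}, generic lines are mapped into lines. If $\varphi(y)=\varphi(y')$, then $y$ and $y'$ are joined to a generic point of the line $x$ by the same line. So $y=y'$.
\end{proof}

\begin{prop}\label{genquad}
If $m=4$, then $\Gamma$ or its dual has a generic embedding.
\end{prop}

\begin{proof}
We distinguish the two values of $a$. Note that $y^\perp\cap y'^\perp$ has dimension 1 for all points $y\neq y'$.

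\textbf{Case 1: $a=2$.} Here $p\neq2$. Define $\varphi(y)\in U\cong\K^3$ as in the previous proof. The map $f\mapsto(1:f:\disc f)$ embeds $U$ in $\Q(4,\K)$. On a line of $U$ with direction $(t-c)^2$ the discriminant is an affine function, so such a line is sent into a line of the quadric.

Suppose $\varphi(y)=\varphi(y')$, with $y,y'$ each generic. Let $\ell$ be a generic line, and put $z=\proj_\ell y$, $z'=\proj_\ell y'$. By Lemma~\ref{linear}, the function $f\mapsto\disc(f-\varphi(y))$ vanishes at $\varphi(z)$ and at $\varphi(z')$. On the image of $\ell$ it is affine, and it is nonzero because $\varphi(y)$ is generic over $\ell$. Since $\varphi$ is injective on the generic points of $\ell$, we get $z=z'$. So $y^\perp\cap y'^\perp$ contains a point of dimension 2 over $(y,y')$, and $y=y'$.

Thus generic points, and hence generic lines, are mapped injectively to points and lines of $\Q(4,\K)$. This is a generic embedding of the dual of $\Gamma$.

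\textbf{Case 2: $a=1$.} For a generic walk $(z,n,z')$, with $n$ a line, consider the function
$$y\mapsto\frac{\xi_n(\proj_ny)-\xi_n(z')}{\xi_n(\proj_ny)-\xi_n(z)}.$$
By Lemma~\ref{coord}, its restriction to a generic line $\ell$ is a M\"obius function of $\xi_\ell$, with zero $\proj_\ell z'$ and pole $\proj_\ell z$. Take a generic walk with consecutive points $z_0,z_1,z_2,u,z_3$, and add it to the parameters. Multiplying the above functions along the walk, we obtain functions $F_0=1,F_1,F_2,F_3$ such that, for $y$ generic on a generic line $\ell$,
\begin{equation}\label{line}
\varphi(y):=(F_0(y):\cdots:F_3(y))=\Big(c_i\big(\xi_\ell(y)-\xi_\ell(\proj_\ell z_i)\big)\Big)_{0\leq i\leq3}.
\end{equation}
The scalars $c_i\neq0$ do not depend on $y$. So $\varphi$ maps the generic points of $\ell$ injectively into a line $\psi(\ell)$.

Let $w$ be a generic point, $n$ a generic line through $w$, and $y$ generic on $n$. We form $\eta_n$ and $\tau_{z_i}$ with $w$ in the role of $x$. Comparing (\ref{line}) at $y$ and at $w$ gives
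\begin{equation}\label{plane}
\varphi(y)=\Big(F_i(w)\big(\eta_n(y)-\tau_{z_i}(n)\big)\Big)_{0\leq i\leq3}.
\end{equation}
By Lemma~\ref{linear}, the differences of the $\tau_{z_i}$ lie in the 2-dimensional space $hU$, and $\tau_{z_1}-\tau_{z_0}$ and $\tau_{z_2}-\tau_{z_1}$ form a basis of it. Hence $\varphi(y)$ is a generic point of a plane $H_w$ depending only on $w$, and its first three coordinates give a generic point of $\PP^2(\K)$.

The last statement involves only $z_0,z_1,z_2$, so it also holds for $w=z_3$. We apply it to $y=\proj_\ell z_3$, with $\ell$ generic. By (\ref{line}), the line $\psi(\ell)$ then contains a generic point of the plane $X_3=0$. So the locus of the image of a generic point of $\Gamma$ contains that plane. This locus is irreducible and $F_3\neq0$, hence it is $\PP^3(\K)$. In particular, a generic point is algebraic over its image. We also obtain:

\begin{itemize}
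\item[$(*)$] If $y$ is generic and $w$ is generic in $y^\perp$, then $H_w$ is not algebraic over $y$.
\end{itemize}
Indeed, a generic point of $w^\perp$ is generic over $y$, and its image lies in $H_w$.

Now suppose $\varphi(y)=\varphi(y')$, with $y,y'$ each generic. Choose $w$ generic in $y^\perp$, and then $\ell$ generic through $y'$. If $\psi(\ell)\subseteq H_w$, then $H_w=H_{y'}$, contrary to $(*)$. So $\psi(\ell)\cap H_w=\{\varphi(y')\}$, and $y'$ is algebraic over $(\ell,w)$. As $(y',\ell)$ has dimension 3 over $w$, the line $\ell$ is generic over $w$. Then $\proj_\ell w$ is also mapped to $\psi(\ell)\cap H_w$, so it equals $y'$. Thus $w\in y^\perp\cap y'^\perp$, which forces $y=y'$. So $\varphi$ is injective.

The locus $\cC$ of $\psi(\ell)$ is therefore an irreducible hypersurface of the Klein quadric, cut out by a form of some degree $d$. The lines of the quadric through a point span its tangent space, so a generic line of the quadric meets $\cC$ transversally. In other words, for a generic incident point-plane pair $(\varphi(y),\Pi)$, there are $d$ distinct members of $\cC$ through $\varphi(y)$ in $\Pi$. Each of them is generic in $\cC$ and has $\varphi(y)$ as a generic point, so it lies in $H_y$. Hence $d=1$, and $\cC$ consists of the isotropic lines of an alternating form, with $H_y=\varphi(y)^\perp$. If the form were degenerate, then we would have $H_w=H_y$ in $(*)$. So $\varphi$ is a generic embedding.
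\end{proof}

\section{Non-existence of further completions}\label{completion}

In this section $\varphi_0$ is a generic embedding, and $\psi_0$ is the associated injection on a definable set containing the generic lines. A flag $(y,\ell)$ is \emph{good} if both maps are defined on it and $\varphi_0(y)\in\psi_0(\ell)$. The flags that are not good form a set of dimension at most $m-1$.

Given maps $\varphi$ on points and $\psi$ on lines, we call a point-line pair $(y,\ell)$ in their domains \emph{wrong} if $y\in\ell$ and $\varphi(y)\notin\psi(\ell)$, and \emph{missing} if $y\notin\ell$ and $\varphi(y)\in\psi(\ell)$. Suppose that $\varphi$ is a definable injection and maps almost all (i.e., all but finitely many) points of $\ell$ into $\psi(\ell)$. Then $\ell$ occurs in only finitely many wrong or missing pairs. So the point of such a pair is algebraic over the line.

\subsection{Projective planes}

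Let $m=3$. A \emph{chart} consists of definable injections $\varphi$ and $\psi$ from cofinite sets of points and lines of $\Gamma$ to the points and lines of $\PP^2(\K)$, such that every element occurs in only finitely many wrong pairs.

\begin{lemma}\label{planechart}
There is a chart.
\end{lemma}

\begin{proof}
For a line $n$, the flags $(z,\ell)$ with $z\in n$ form a set of dimension 2 and degree 1. By (G4), for almost all $n$ its generic member $(z,\ell)$ is good. Let $C$ be the locus of $\varphi_0(z)$ over $\acl(n)$. The line $\psi_0(\ell)$ is generic over $n$ and determines $z=\ell\cap n$. By (G3) it meets the curve $C$ in one point only. So $C$ is a line, which we call $\psi(n)$. The map $\psi$ is definable and injective. Dually we define $\varphi$ on almost all points. These maps agree with $\varphi_0,\psi_0$ outside sets of dimension at most 1. By (G4), such sets contain the generic elements of only finitely many panels. Removing the corresponding elements from the domains, we obtain a chart.
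\end{proof}

\begin{lemma}\label{planeexact}
A chart has no wrong and no missing pairs.
\end{lemma}

\begin{proof}
Let $(v,\ell)$ be wrong and let $n$ be generic through $v$. Then $\psi(n)$ is generic through $\varphi(v)$, and it meets $\psi(\ell)$ in $\varphi(w)$ for a generic point $w$ of $\ell$. The pair $(w,n)$ is missing. Conversely, let $(w,n)$ be missing and let $v$ be generic on $n$. The line $vw$ is generic through $w$, so $\psi(vw)$ meets $\psi(n)$ only in $\varphi(w)$. Hence $(v,vw)$ is wrong.

So we may suppose that there is a wrong pair, and we add it to $k$. Performing both steps, we obtain a definable function $g$ such that $(v,g(v))$ is wrong for every generic point $v$. Let $n$ be a generic line and $v$ generic on $n$. By the first step, $\psi(n)\cap\psi(g(v))=\{\varphi(w)\}$ with $(w,n)$ missing. So $w$ is algebraic over $n$, and by conjugacy it is the same for all generic $v$ on $n$.

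Choose a vector $\bar v$ representing $\varphi(v)$, and let $\lambda_v$ be the linear form with kernel $\psi(g(v))$ and $\lambda_v(\bar v)=1$. For independent generic $v,v'$, we have shown that $\lambda_v$ and $\lambda_{v'}$ are proportional on the span of $\bar v,\bar v'$. This means
$$\lambda_v(\bar v')\,\lambda_{v'}(\bar v)=1.$$
Take three generic points $v_1,v_2,v_3$ of a generic line $n$, and write $\sum c_i\bar v_i=0$ with $c_i\neq0$. Then $\sum c_i/\lambda_{v_i}(\bar v)=0$ for generic $v$, so $\sum c_i/\lambda_{v_i}$ is the zero function. But the lines $g(v_i)$ are distinct, since $g(v_i)$ meets $n$ exactly in $v_i$. Hence the three poles cannot cancel, a contradiction.
\end{proof}

\begin{prop}\label{planes}
The plane $\Gamma$ is definably isomorphic to $\PP^2(\K)$.
\end{prop}

\begin{proof}
Take a chart. By Lemma~\ref{planeexact}, the construction of Lemma~\ref{planechart}, with $(\varphi,\psi)$ in place of $(\varphi_0,\psi_0)$, applies to every line and every point. It extends our chart to one which is defined everywhere. By Lemma~\ref{planeexact} again, this embeds $\Gamma$ as a subplane of $\PP^2(\K)$. Let $X$ be any point of $\PP^2(\K)$. A generic line through $X$ contains two generic points of the plane, so it belongs to the subplane. Two such lines meet in $X$. Hence the subplane is the whole plane.
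\end{proof}

\subsection{Generalized quadrangles}

Let $m=4$ and $p\neq2$. By Proposition~\ref{genquad} and duality we may assume that $\Gamma$ has a generic embedding. Now a \emph{chart} is a definable injection $\varphi$ from a cofinite set of points to $\PP^3(\K)$ such that, for every $v$ in its domain, the generic points of $v^\perp$ are mapped into the plane $\varphi(v)^\perp$. They are then mapped onto the generic points of that plane.

\begin{lemma}\label{quadchart}
There is a chart.
\end{lemma}

\begin{proof}
For a point $v$, the flags $(z,\ell)$ with $z\in v^\perp$ form a set of dimension 3 and degree 1. By (G4), for almost all $v$ its generic member $(z,\ell)$ is good. Let $S$ be the locus of $X=\varphi_0(z)$ over $\acl(v)$; it is a surface. The flag $(X,\psi_0(\ell))$ is generic among the flags of $\W(\K)$ with point in $S$, and $z=\proj_\ell v$. By (G3), the line $\psi_0(\ell)$ meets $S$ only in $X$.

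This intersection is transversal. Otherwise the tangent plane of $S$ at its generic point $X$ would be $X^\perp$. The differential form $\langle X,dX\rangle$ would then vanish on the smooth part of the cone over $S$. So would its exterior derivative, which is twice the alternating form. This is impossible on a 3-dimensional subspace of $\K^4$, as $p\neq2$.

Hence $S$ is a plane, and we define $\varphi(v)$ by $S=\varphi(v)^\perp$. The map $\varphi$ is definable and injective. It agrees with $\varphi_0$ outside a set of dimension at most 2. By (G4), this set contains the generic points of $v^\perp$ for only finitely many $v$, and we remove these $v$ from the domain.
\end{proof}

\begin{lemma}\label{quadlines}
Let $\varphi$ be a chart. For every line $\ell$, almost all points of $\ell$ are mapped into a projective line $\psi(\ell)$. If $\ell$ is generic, then $\psi(\ell)$ is isotropic.
\end{lemma}

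\begin{proof}
Let $y$ be a generic point and $z=\proj_\ell y$. Then $z$ is generic on $\ell$ and $y$ is generic in $z^\perp$. Let $C$ be the locus of $\varphi(z)$ over $\acl(\ell)$. By (G3), applied to the variety of perpendicular pairs in $C\times\PP^3(\K)$, the generic plane $\varphi(y)^\perp$ meets $C$ only in $\varphi(z)$. So $C$ is a line. Two generic points of a generic line have perpendicular images, which gives the last assertion.
\end{proof}

The map $\psi$ is definable and injective. The next lemma is the main point of this section.

\begin{lemma}\label{quadexact}
A chart has no wrong and no missing pairs. Moreover, points with perpendicular images are collinear.
\end{lemma}

\begin{proof}
If $n$ is a generic line through a point $v$ of the domain, then $\psi(n)\subseteq\varphi(v)^\perp$. Call $v$ \emph{normal} if $\psi(n)$ is isotropic, or equivalently, contains $\varphi(v)$. In that case $\psi$ maps the generic lines through $v$ onto the generic isotropic lines through $\varphi(v)$. Call a line \emph{normal} if its generic points are normal. The lines with hyperbolic image form a set of dimension at most 2. Applying (G4) to the sets of lines meeting a given line, we see that almost all lines are normal. So a line which is not algebraic over $k$ is normal.

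\textbf{Step 1.} \emph{Let $(x,\ell)$ be wrong, with $\ell$ normal and $\psi(\ell)\not\subseteq\varphi(x)^\perp$. Then there is a missing pair $(w,n)$, with $w$ generic in $x^\perp$ and $n$ generic among the lines meeting $\ell$.}

Choose $w$ generic in $x^\perp$. The plane $\varphi(w)^\perp$ is generic through $\varphi(x)$. So it meets $\psi(\ell)$ in $\varphi(z)$, with $z$ generic on $\ell$. Over $(x,\ell,z)$, the point $\varphi(w)$ is generic on the line $\varphi(x)^\perp\cap\varphi(z)^\perp$, which does not contain $\varphi(z)$. Hence the line joining $\varphi(z)$ and $\varphi(w)$ is $\psi(n)$, for a generic line $n$ through $z$. We have $w\notin n$, since otherwise $x,z,w$ would form a triangle.

\textbf{Step 2.} \emph{Let $(w,n)$ be missing, with $n$ normal. Then there is a wrong pair $(x,\ell)$ as in Step~$1$, with $x$ generic in $w^\perp$ and $\ell$ generic among the lines meeting $n$.}

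Choose $z$ generic on $n$ and $\ell$ generic through $z$, and put $x=\proj_\ell w$. As $w\notin n$, we have $x\neq z$. So $x$ and $n$ determine $\ell$, and $x$ is generic in $w^\perp$. The line $\psi(\ell)$ is isotropic and contains $\varphi(z)$. If it contained $\varphi(x)$, then $\varphi(x)$ would lie on the line $\varphi(z)^\perp\cap\varphi(w)^\perp=\psi(n)^\perp$, whereas it has dimension 2 over $(w,n)$. So $(x,\ell)$ is wrong. An isotropic line avoiding $\varphi(x)$ is not contained in $\varphi(x)^\perp$.

\textbf{Step 3.} \emph{No normal line occurs in a missing pair.}

Suppose otherwise, and apply Steps 2, 1 and 2 in turn. By (G1) we obtain a wrong pair $(x,\ell)$ in which both $x$ and $\ell$ are generic over $k$. As $x$ is algebraic over $\ell$, we have $\acl(x)=\acl(\ell)$. Apply Step 1 twice, independently, to get missing pairs $(w_1,n_1)$ and $(w_2,n_2)$. The triple $(\ell,n_1,n_2)$ has dimension 7. So $(n_1,n_2)$ has dimension 6, and $\ell$ has dimension 1 over $A=\acl(n_1,n_2)$. The points $w_1,w_2$ are defined over $A$.

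Let $(x_j,\ell_j)$, $j=1,2,3$, be independent conjugates of $(x,\ell)$ over $A$. Then $(n_1,n_2,\ell_1,\ell_2,\ell_3)$ has dimension 9. The $\psi(\ell_j)$ are distinct isotropic transversals of the skew isotropic lines $\psi(n_1),\psi(n_2)$. In $\Q(4,\K)$ they are three points of a smooth conic. They span a plane whose polar line meets the quadric only in the two points $\psi(n_1),\psi(n_2)$; here we use $p\neq2$. Hence $n_1,n_2$ are algebraic over $(\ell_1,\ell_2,\ell_3)$. It follows that $(x_1,x_2,x_3)$ has dimension 9. But the points $\varphi(x_j)$ lie on the line $\varphi(w_1)^\perp\cap\varphi(w_2)^\perp$, and collinear triples in $\PP^3(\K)$ have dimension at most 7. This is a contradiction.

By Step 1, it also follows that no normal line with isotropic image occurs in a wrong pair.

\textbf{Step 4.} \emph{Normal points $z\neq z'$ with perpendicular images are collinear.}

If not, choose $w$ generic in $z^\perp\cap z'^\perp$. The lines $zw$ and $z'w$ are normal, and their images are generic isotropic lines through $\varphi(z)$ and $\varphi(z')$, respectively. These images are disjoint, as $\W(\K)$ has no triangles. But both contain $\varphi(w)$, by Step 3.

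\textbf{Step 5.} \emph{Conclusion.}

Let $v$ be in the domain and let $z$ be generic in $v^\perp$. A generic point of the line joining $\varphi(v)$ and $\varphi(z)$ is $\varphi(z')$, where $z'$ is generic in $v^\perp$ over $v$. Both $z$ and $z'$ are generic points of normal lines, so they are collinear by Step 4. Hence $z'$ is a generic point of the line $vz$, and $\psi(vz)$ contains $\varphi(v)$. So all points of the domain, and all lines, are normal. In particular there are no missing pairs, and the last assertion of the lemma holds.

If $(x,\ell)$ were wrong, then $\psi(\ell)\subseteq\varphi(x)^\perp$ by Step 1. For generic $n$ through $x$, the line $\psi(n)$ would meet $\psi(\ell)$ in $\varphi(z)$, with $z$ generic on $\ell$. Then $(z,n)$ would be missing.
\end{proof}

\begin{prop}\label{quadrangles}
The quadrangle $\Gamma$ is definably isomorphic to $\W(\K)$ or to $\Pa(\K)$.
\end{prop}

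\begin{proof}
Take a chart $\varphi$. By Lemma~\ref{quadexact}, the construction of Lemma~\ref{quadchart}, with $(\varphi,\psi)$ in place of $(\varphi_0,\psi_0)$, applies to every point. So we may assume that $\varphi$ is defined everywhere, and we apply Lemma~\ref{quadexact} to this chart.

We identify the point set with a dense constructible set $D\subseteq\PP^3(\K)$, and the line set with a family $\cL$ of projective lines, each having almost all its points in $D$. From now on $\perp$ refers to the polarity. Every isotropic line with two points in $D$ belongs to $\cL$. As all points are normal, each point of $D$ lies on only finitely many hyperbolic members of $\cL$. Put $Z=\PP^3(\K)\setminus D$. Call a point $w$ a \emph{pole} if the generic points of $w^\perp$ lie in $Z$. There are finitely many poles, and they lie in $Z$. We make three observations.

\begin{itemize}
\item[(a)] \emph{If $H\in\cL$ is hyperbolic, then $H^\perp\subseteq Z$.} A point of $H^\perp\cap D$ would form a triangle with two points of $H$.

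\item[(b)] \emph{If $y\in D$, and $w\in Z\cap y^\perp$ is not a pole, then $w\in H^\perp$ for some hyperbolic $H\in\cL$ through $y$.} A generic isotropic line $L$ through $w$ belongs to $\cL$, and $L\cap y^\perp=\{w\}$. So the line $H$ joining $y$ to its projection onto $L$ in $\Gamma$ is hyperbolic. It lies in $w^\perp$.

\item[(c)] \emph{A point $w\in Z$ which is not a pole lies on infinitely many lines contained in $Z$.} Indeed, the lines $H$ in (b) cover the generic points $y$ of $w^\perp$.
\end{itemize}

If $Z$ is empty, then $\Gamma=\W(\K)$ by (a). Otherwise $\dim Z=2$, by (c) or by the existence of a pole. Let $S$ be a 2-dimensional component of the closure of $Z$, and let $y$ be generic. By Bertini's theorem, $S\cap y^\perp$ is an integral curve of the same degree as $S$. By (b) it is one of the finitely many lines $H^\perp$ with $y\in H$. So $S$ is a plane $\infty^\perp$, and the line $H=y\infty$ belongs to $\cL$.

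Suppose there is a second such plane $\infty'^\perp$. We use the same letters for points and for vectors representing them. For generic $\lambda$, the equation $\langle y+\lambda\infty,y+\mu\infty'\rangle=0$ has a solution $\mu$, which is transcendental over $y$. This gives a triangle in $\Gamma$. So $\infty$ is the only pole, and $Z\setminus\infty^\perp$ has dimension at most 1. Now (c) shows that $Z\subseteq\infty^\perp$.

Suppose $v\in D\cap\infty^\perp$. There is no hyperbolic $H\in\cL$ through $v$, since $H^\perp$ would be the isotropic line $v^\perp\cap\infty^\perp=v\infty$. By (b), all points of $v\infty$ other than $\infty$ lie in $D$. But one of them lies on $(y\infty)^\perp$, for generic $y$, contrary to (a). Hence $Z=\infty^\perp$.

By (a) and (b), every $y\in D$ lies on exactly one hyperbolic member of $\cL$, namely $y\infty$. So $\Gamma=\Pa(\K)$.
\end{proof}

\section{Verification of the examples}

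The geometries in the Main Result are clearly definable. For completeness we recall why $\Pa(\K)$ is a generalized quadrangle. Let $y$ be one of its points and $L$ one of its lines, with $y\notin L$. We need a unique line of $\Pa(\K)$ through $y$ which meets $L$ outside $\infty^\perp$.

If $\infty\in L$, then this is the line joining $y$ to $y^\perp\cap L$. Otherwise $L$ is isotropic. Put $w=L\cap\infty^\perp$, so that $L$ and $\infty$ span $w^\perp$. If $y\notin w^\perp$, then $y\infty$ misses $L$, and $y^\perp\cap L$ is a point outside $\infty^\perp$. If $y\in w^\perp$, then $y^\perp\cap L=\{w\}$, and $y\infty$ meets $L$ outside $\infty^\perp$. In each case the line exists and is unique.

A definable injection of a constructible set into itself is surjective, by Ax's theorem \cite{Ax}. So there is no definable bijection between any two of the following sets: the affine line, the projective line, and the projective line with one extra point. The lines of $\Pa(\K)$ are of the first kind, those of $\W(\K)$ and its dual of the second, and those of the dual of $\Pa(\K)$ of the third. In $\W(\K)$, three points of a hyperbolic line have infinitely many common neighbours. In $\Q(4,\K)$, with $p\neq2$, three pairwise non-collinear points have at most two. So the four quadrangles are distinct. Together with Propositions~\ref{planes} and~\ref{quadrangles}, this proves the Main Result.

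In the situation of the Main Corollary, $\Gamma$ is the directed union of the $\Gamma_r$. So it is an infinite plane or quadrangle definable in $\overline{\F}_q$. In the first case each $\Gamma_r$ is a subplane of a Pappian plane. In the second case the isomorphism given by the Main Result, and the point $\infty$ if it occurs, are defined over some $\F_{q^{r_0}}$. If $r_0$ divides $r$, then this isomorphism commutes with the $q^r$-th power map, so it restricts to an isomorphism between the geometries of rational elements. This proves the Main Corollary.

\end{document}
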